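\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathsf k}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\bW}{\mathbf W}
\newcommand{\vac}{\mathbf 1}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\KL}{\mathrm{KL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Simplicity and unitarity of $\cW$-algebras]
{On simplicity, singular vectors and unitarity of $\cW^\kappa(\g,f)$}
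\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra, $f\in\g$ a nilpotent element, and $\cW^\kappa(\g,f)$ the universal $\cW$-algebra at level $\kappa$. We compute its vacuum determinant for all $\g$ and $f$. We deduce that $\cW^\kappa(\g,f)$ is simple if and only if either $V^\kappa(\g)$ is simple, or $f$ is principal and $\kappa+\mathbf h^\vee$ is a positive integer. We also realize the simple quotient, at every level, as the reduction of an irreducible subquotient of $V^\kappa(\g)$. Finally, we use minimal singular vectors to classify the unitary simple principal $\cW$-algebras of types $A$, $D$, $E$. This extends the Friedan--Qiu--Shenker list of central charges to arbitrary rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $\ell$, with Coxeter number $h$, dual Coxeter number $\mathbf h^\vee$ and lacing number $r^\vee$. For a nilpotent element $f\in\g$, the quantum Drinfeld--Sokolov reduction $H_f$ sends the universal affine vertex algebra $V^\kappa(\g)$ to the universal $\cW$-algebra $\cW^\kappa(\g,f)$ \cite{KRW}. We write $L_\kappa(\g)$ and $\cW_\kappa(\g,f)$ for their simple graded quotients. Gorelik and Kac \cite{GK} computed the determinant of the invariant form on $V^\kappa(\g)$ and found the levels at which $V^\kappa(\g)$ is simple. Their formula is the basis of the work of Jiang and Wu \cite{JW}, who determine the singular vectors of least conformal weight in types $B$ and $C$. References for the other types can be found in \cite{JSW}, where Jiang, Song and Wu determine generators of the maximal ideal of $V^\kappa(\g)$.

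For general $f$, even the levels at which $\cW^\kappa(\g,f)$ is simple were, to our knowledge, unknown. Gorelik and Kac found them for minimal $f$, and they computed the vacuum determinant of the Virasoro algebra \cite{GK}. Creutzig and Linshaw proved simplicity at generic level \cite{CL}. For principal $f$, Arakawa expressed the irreducible characters through Kazhdan--Lusztig polynomials \cite{Ar07}. The main obstacle is that $H_f(L_\kappa(\g))$ is often zero, and then the maximal ideal of $V^\kappa(\g)$ reduces to the whole $\cW$-algebra.

We solve the problem for all $\g$, $f$ and $\kappa$. Theorem~\ref{thm:det} gives the vacuum determinant, and Theorem~\ref{thm:simple} states that
\[
\cW^\kappa(\g,f)\text{ is simple}
\iff
\begin{cases}
V^\kappa(\g)\text{ is simple, or}\\
f\text{ is principal and }\kappa+\mathbf h^\vee\in\ZZ_{\geq1}.
\end{cases}
\]
Both rest on Theorem~\ref{thm:jantzen}: the functor $H_f$ takes the Jantzen filtration of $V^\kappa(\g)$ to that of $\cW^\kappa(\g,f)$, up to a shift of the index. In particular, $\cW_\kappa(\g,f)$ is always the reduction of an irreducible subquotient of $V^\kappa(\g)$. When the shift is zero this subquotient is $L_\kappa(\g)$, as conjectured in \cite{KRW,KW08} and proved in special cases in \cite{Ar05,Ar07,AvE,DR}. A positive shift occurs exactly when $H_f(L_\kappa(\g))=0$, and that conjecture then says nothing about the ideals of $\cW^\kappa(\g,f)$.

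The determinant also locates minimal singular vectors (Proposition~\ref{prop:minimal}), and these control unitarity. Let $\g$ be simply laced, $f$ principal and $\kappa\neq-h$, and let $c$ be the central charge. Theorem~\ref{thm:unitary} states that
\[
\cW_\kappa(\g,f)\text{ is unitary}
\iff
c\geq\ell\quad\text{or}\quad
c=\ell\Bigl(1-\frac{h(h+1)}{m(m+1)}\Bigr)\text{ for some }m\in\ZZ_{\geq h}.
\]
At all other central charges there is no unitary positive energy module (Corollary~\ref{cor:modules}). For $\g=\mathfrak{sl}_2$ this is due to Friedan, Qiu and Shenker \cite{FQS} and to Goddard, Kent and Olive \cite{GKO}. We take from \cite{FQS} the idea of following the sign of a determinant across its first zero. In higher rank, Mizoguchi \cite{Miz} studied the constraints on unitarity for $\mathfrak{sl}_3$; see \cite{BS} for the physics literature. Carpi, Tanimoto and Weiner \cite{CTW} treated $\mathfrak{sl}_3$ with $c\geq2$. Unitarity at the discrete values is a theorem of Arakawa, Creutzig and Linshaw \cite{ACL}, which we quote.

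Section~2 collects the results that we use. Section~3 compares the two Jantzen filtrations. The determinant and the minimal conformal weights are computed in Section~4. Sections~5 and~6 treat simplicity and unitarity.

\section{Preliminaries}

\subsection{Affine vertex algebras}
Fix a Cartan subalgebra $\h\subset\g$, with roots $\Delta\supset\Delta^+$, highest root $\theta$, Weyl vector $\rho$ and Weyl group $W$. We identify $\h$ with $\h^*$ by the invariant form with $(\theta|\theta)=2$. Put
\[
\kk=\kappa+\mathbf h^\vee,\qquad \kk_\alpha=\frac{2\kk}{(\alpha|\alpha)}\quad(\alpha\in\Delta).
\]
If $\kk\in\QQ_{>0}$, write $r^\vee\kk=p/q$ and $\kk_\alpha=p_\alpha/q_\alpha$ in lowest terms. Thus $(p_\alpha,q_\alpha)=(p,q)$ for short $\alpha$. In simply laced types all roots count as short.

For an integral weight $\lambda$, set
\[
\chi_\lambda=\frac{\sum_{w\in W}\det(w)e^{w(\lambda+\rho)}}{\sum_{w\in W}\det(w)e^{w\rho}}.
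\]
For dominant $\lambda$ this is the character of the simple $\g$-module $L_\g(\lambda)$.

Let $\KL_\kappa$ be the category of $\ZZ$-graded $\widehat\g$-modules of level $\kappa$ on which $\g$ acts locally finitely and $t\g[t]$ acts locally nilpotently. Here $a(-n)$ has degree $n$. Let $V_{\nu,d}\in\KL_\kappa$ be the module induced from $L_\g(\nu)$ placed in degree $d$. We write $V=V^\kappa(\g)=V_{0,0}$, and $V^\vee$ for its contragredient module. The character of a graded module is $\ch M=\sum_d\zeta^d\ch_\g M[d]$.

\subsection{Shapovalov form and Jantzen filtration}
Let $A=\CC[\epsilon]_{(\epsilon)}$ and $\KK=\CC(\epsilon)$. Let $V_A\subset V_\KK$ be the vacuum modules of level $\kappa+\epsilon$ over these rings. The normalized invariant form on $V_\KK$ is nondegenerate. Let $V_A^\vee\supset V_A$ be the dual lattice of $V_A$, so that $V_A^\vee/\epsilon V_A^\vee\cong V^\vee$. The Jantzen filtration is
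\[
\cF^iV=\text{image of }V_A^i\text{ in }V=V_A/\epsilon V_A,
\qquad V_A^i=V_A\cap\epsilon^iV_A^\vee .
\]
Its first step is the maximal graded ideal $N_\kappa(\g)$.

\begin{theorem}[\cite{GK}]\label{thm:GK}
One has $\sum_{i\geq1}\ch\cF^iV=\Psi_\kappa\ch V$, where
\begin{equation}\label{eq:Psi}
\Psi_\kappa=\sum_{\substack{r,m\in\ZZ_{\geq1},\ \alpha\in\Delta\\ r=m\kk_\alpha+\langle\rho,\alpha^\vee\rangle}}\zeta^{rm}\chi_{-r\alpha}
\;+\;\delta_{\kk,0}\,\ell\sum_{r,m\geq1}\zeta^{rm}.
\end{equation}
The vertex algebra $V$ fails to be simple exactly when $\kk=0$, or $\kk\in\QQ_{>0}$ and $p\geq2$.
\end{theorem}

\subsection{$\cW$-algebras}
Let $(e,2x,f)$ be an $\mathfrak{sl}_2$-triple with $x\in\h$ dominant, and let $\g=\bigoplus_j\g_j$ be the eigenspace decomposition for $\operatorname{ad}x$. For $M\in\KL_\kappa$, the reduction $H_f^\bullet(M)$ is the cohomology of the complex
\[
C(M)=M\otimes F^{\rm ne}\otimes F^{\rm ch}
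\]
of \cite{KRW}. Here $F^{\rm ch}$ is the ghost system of $\g_{>0}$, and $F^{\rm ne}$ is generated by fields $\Phi_y$, $y\in\g_{1/2}$, with
\[
[\Phi_{y(m)},\Phi_{y'(n)}]=\delta_{m+n,-1}(f|[y,y']).
\]
Put $\Phi_y=0$ for $y\in\g_{\geq1}$. The differential involves only the action of $\g_{>0}[t,t^{-1}]$ on $M$. An element of $M\otimes F^{\rm ne}$ is a cocycle if and only if it is killed by $y(n)+\Phi_{y(n)}$ for all $y\in\g_{>0}$ and $n\geq0$.

We write $H=H_f=H_f^0$ and $\cW=\cW^\kappa(\g,f)=H(V)$. The space $H(M)$ is graded by conformal weight, to which a vector of $M[d]$ of $\h$-weight $\mu$ contributes $d-\mu(x)$. Put $\ch H(M)=\sum_n\dim H(M)[n]\,\zeta^n$. We denote by $\chi_\lambda(\zeta)$ and $\Psi_\kappa(\zeta)$ the results of the substitution $e^\mu\mapsto\zeta^{-\mu(x)}$.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{\cite{KW04}} The algebra $\cW$ is freely generated, with $\dim(\g^f\cap\g_{-j})$ generators of weight $j+1$. Each of its elements is represented by a cocycle in the subalgebra of $C(V)$ generated by $F^{\rm ne}$ and the currents $J^a$, $a\in\g_{\leq0}$. Here $J^a$ is the sum of $a$ and a quadratic expression in the ghosts, and these currents generate an affine vertex algebra of $\g_{\leq0}$.
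\item \textup{\cite[\S4]{Ar15a}} One has $H_f^i(M)=0$ for $i\neq0$ and $M\in\KL_\kappa$. In particular $H$ is exact. Moreover $\ch H(V_{\nu,d})=\zeta^d\chi_\nu(\zeta)\ch\cW$.
\item \textup{\cite[\S4]{Ar15a}} Let $M\in\KL_\kappa$ be finitely generated, with associated variety $X_M\subset\g$, a closed invariant cone. Then $X_{H(M)}=X_M\cap\mathcal S_f$, where $\mathcal S_f$ is the Slodowy slice. One has $H(M)\neq0$ if and only if $f\in X_M$.
\end{enumerate}
\end{theorem}

In \cite{KW04}, the complex $C(V)$ is replaced by a quasi-isomorphic subcomplex of finite rank in each conformal weight. This can be done over the polynomial ring $\CC[\kk]$. Every fibre has cohomology in degree $0$ only. Hence the same holds over $\CC[\kk]$, and $H^0$ is free and commutes with base change. We put $\cW_A=H(V_A)$ and $\cW_\KK=H(V_\KK)$.

The vertex algebra $\cW_\KK$ is conformal, with $\cW_\KK[0]=\KK\vac$ and $L_1\cW_\KK[1]=0$. It therefore has a unique bilinear form such that $(\vac,\vac)=1$ and
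\begin{equation}\label{eq:invariance}
(Y(a,z)b,c)=\bigl(b,\,Y(e^{zL_1}e^{\pi iL_0}z^{-2L_0}a,z^{-1})c\bigr);
\end{equation}
see \cite{Li}, and \cite{AvE,KMP} for $\cW$-algebras. The Sugawara operators $L_{\pm1}$ on $V_\KK$ kill $\vac$, and their brackets with the currents do not involve the level. So they preserve $V_A$. Being adjoint to each other, they also preserve $V_A^\vee$. It follows that $L_{\pm1}$ preserve $\cW_A$ and $H(V_A^\vee)$, even when $\kk=0$. For the same reason the form is defined over $\CC[\kk]$.

Let $\det_n\in\CC[\kk]$ be its determinant in conformal weight $n$, defined up to a nonzero constant. Put
\[
\cW_A^\vee=\{b\in\cW_\KK:(\cW_A,b)\subset A\},\qquad
\cF^i\cW=\text{image of }\cW_A\cap\epsilon^i\cW_A^\vee\text{ in }\cW .
\]
Then $\cF^i\cW=\cW$ for $i\leq0$, and $\cF^1\cW$ is the radical of the form, that is, the maximal graded ideal. If $\kk\neq0$, all ideals of $\cW$ are graded.

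\begin{lem}\label{lem:euler}
Let $M\in\KL_\kappa$ have finite-dimensional graded pieces, in nonnegative degrees, and suppose that the Casimir operator of $\widehat\g$ acts on $M$ by zero. Write $\ch M=\sum a_{\nu,d}\ch V_{\nu,d}$. Then
\[
\ch H(M)=\ch\cW\cdot\sum a_{\nu,d}\,\zeta^d\chi_\nu(\zeta).
\]
In particular, $\ch H(V^\vee)=\ch\cW$.
\end{lem}

\begin{proof}
The Casimir operator vanishes on $V_{\nu,d}$ exactly when $(\nu|\nu+2\rho)=2\kk d$, and only such pairs $(\nu,d)$ occur. Fix $n$. There is $d_0$ such that $d-\nu(x)>n$ for all such pairs with $d\geq d_0$.

Suppose that $M$ lives in degrees $\geq d_0$. It is the union of a chain of submodules whose successive quotients are quotients of such modules $V_{\nu,d}$ with $d\geq d_0$. By Theorem~\ref{thm:known}(2), neither side of the formula has a term of degree $\leq n$.

In general, let $d$ be the lowest degree of $M$. A finite sum of modules $V_{\nu,d}$ maps to $M$, bijectively in degree $d$. The kernel and cokernel live in higher degrees. Both sides of the formula are additive, and they agree on $V_{\nu,d}$. Descending induction on $d$ shows that they agree up to degree $n$.
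\end{proof}

\section{Jantzen filtration of $\cW^\kappa(\g,f)$}

\begin{theorem}\label{thm:jantzen}
The form on $\cW_\KK$ is nondegenerate. For every $\kappa\in\CC$ there is an integer $i_0\geq0$ such that
\[
H(V_A^\vee)=\epsilon^{-i_0}\cW_A^\vee,
\qquad
H(\cF^iV)=\cF^{i-i_0}\cW\quad(i\geq0).
\]
\end{theorem}

The theorem will be deduced from Lemma~\ref{lem:generate} and Proposition~\ref{prop:faithful}.

Let $G$ be the simply connected group with Lie algebra $\g$. Its algebra of chiral differential operators \cite{AG,GMS} is
\[
\cD=U(\widehat\g)\otimes_{U(\g[t]\oplus\CC K)}\cO(G[[t]]),
\]
where $\g[t]$ acts by left translations and $K$ acts by $\kappa$. It is a graded vertex algebra and an object of $\KL_\kappa$. It contains $V$ and the commutative subalgebra $\cO(G[[t]])$, and
\[
[a(m),u_{(n)}]=(a\cdot u)_{(m+n)}\qquad(a\in\g,\ u\in\cO(G)).
\]
It also contains currents $a^R$ of level $-\kappa-2\mathbf h^\vee$ which commute with $V$. As a module for these currents, $\cD$ is induced from $\cO(G[[t]])$ with its action by right translations.

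The vertex algebra $\bW=H(\cD)$ contains $\cW$, since $H$ is exact. It was introduced by Arakawa \cite{Ar18}, who states its simplicity on the basis of its associated variety. The conformal weights of $\bW$ are not bounded below, and we give a direct proof of the property that we need.

\begin{lem}\label{lem:generate}
If $I$ is an ideal of $\bW$ with $I\cap\cW\neq0$, then $I=\bW$.
\end{lem}

\begin{proof}
Let $\widetilde I\subset C(\cD)$ be the space of cocycles of degree $0$ whose classes lie in $I$. It is stable under the modes of every cocycle of degree $0$.

Let $G_+$ and $P$ be the connected subgroups with Lie algebras $\g_{>0}$ and $\g_{\leq0}$. The cocycles in $\cO(G)$ are exactly the left $G_+$-invariant functions. The open subset $G_+P\cong G_+\times P$ of $G$ is the nonvanishing locus of one such function $g_0$.

Put $B_0=\cO(G[[t]])\otimes F^{\rm ne}$. We regard it as a polynomial ring over $\cO(G[[t]])$ in the variables $\Phi_{y(-m)}$, $m\geq1$, so it is a domain. Fix a basis $\{a_i\}$ of $\g_{\leq0}$. Let $B$ be the span of the PBW monomials in the $J^{a_i}_{(-m)}$, $m\geq1$, applied to $B_0$. The number of factors defines a filtration of $B$ by order. The symbol of an element is a polynomial in the $J^{a_i}_{(-m)}$ with coefficients in $B_0$. By Theorem~\ref{thm:known}(1), $\widetilde I\cap B\neq0$.

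\smallskip
\noindent\textbf{Step 1.} $\widetilde I\cap B_0\neq0$.
Since $\cO(G)^{G_+}[g_0^{-1}]\cong\cO(P)$, there are $u_j\in\cO(G)^{G_+}$ with $\det(a_i\cdot u_j)\neq0$. Let $b\in\widetilde I\cap B$ have positive order, and let $m$ be maximal such that its symbol involves a variable $J^{a_i}_{(-m)}$. Nonnegative modes of functions lower the order, and $u_{j(m-1)}$ acts on the symbol of $b$ by
\[
-\sum_i(a_i\cdot u_j)\,\frac{\partial}{\partial J^{a_i}_{(-m)}}.
\]
The result is nonzero for some $j$. So $\widetilde I\cap B$ contains a nonzero element of smaller order, and we conclude by induction.

\smallskip
\noindent\textbf{Step 2.} $\widetilde I\cap\cO(G[[t]])\neq0$.
For $y\in\g_{1/2}$, the function $\exp(y')\mapsto(f|[y',y])$ is an additive character of $G_+$. Extend it to $G_+P$, constantly along $P$, and multiply it by a high power $g$ of $g_0$. After adjusting the sign we obtain $v\in\cO(G)$ with
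\[
y'\cdot v=-g\,(f|[y',y])\qquad(y'\in\g_{>0}).
\]
Then $v+g\Phi_y$ is a cocycle. For $n\geq0$, its $n$-th mode acts on $B_0$ by $\sum_{j\geq0}g_{(-1-j)}\Phi_{y(n+j)}$.

Suppose that $b\in\widetilde I\cap B_0$ involves a variable $\Phi_{y'(-m)}$, and take $m$ maximal. Then $g\,\Phi_{y(m-1)}b\in\widetilde I$. This element has smaller degree in the $\Phi$'s. It is nonzero for some $y$, because $(f|[\,\cdot\,,\cdot\,])$ is nondegenerate on $\g_{1/2}$. We again conclude by induction.

\smallskip
\noindent\textbf{Step 3.} $I=\bW$.
The currents $a^R$ are cocycles. The right action of $t\g[t]$ on $\cO(G[[t]])$ is locally nilpotent, with invariants $\cO(G)$. So $\widetilde I\cap\cO(G)$ is a nonzero subspace of $\cO(G)^{G_+}$, stable under right translations. It has no common zero on $G$. Hence $\sum_{i=1}^sg_iu_i=1$ for some $u_i\in\widetilde I\cap\cO(G)$ and $g_i\in\cO(G)$.

The modes of functions commute with one another, and on $\cD$ we have
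\[
1=\sum_ig_{i(-1)}u_{i(-1)}+\sum_i\sum_{n\neq0}g_{i(-1-n)}u_{i(-1+n)}.
\]
Each term of the last sum contains a nonnegative mode. That sum therefore lowers the PBW filtration of $\cD$ and is locally nilpotent. Thus $\sum_ig_{i(-1)}u_{i(-1)}$ is invertible, and the Koszul complex of the operators $u_{1(-1)},\dots,u_{s(-1)}$ on $\cD$ is exact.

These operators commute with $\g_{>0}[t,t^{-1}]$. We obtain a finite exact sequence of complexes
\[
0\to C(\cD)\to\cdots\to C(\cD)^{\oplus s}\to C(\cD)\to0.
\]
Each term has cohomology in degree $0$ only, so the sequence of zeroth cohomologies is exact. In particular $\bW=\sum_iu_{i(-1)}\bW\subset I$.
\end{proof}

By Lemma~\ref{lem:euler}, $H(V^\vee)$ has no negative weights, and its weight $0$ space is a line. Let $\mathrm{pr}\colon H(V^\vee)\to\CC$ be the projection onto this line.

\begin{prop}\label{prop:faithful}
For every nonzero $w\in\cW$ there are $v\in H(V^\vee)$ and $n\in\ZZ$ with $\mathrm{pr}(w_{(n)}v)\neq0$.
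\end{prop}

\begin{proof}
Let $\cD'$ be the span of the subspaces $a^R(-n)\cD$ with $a\in\g$ and $n\geq0$. It is a graded $V$-submodule, stable under the translation operator $\partial$. As a $\g[t]$-module, $\cD/\cD'$ is $\cO(G[[t]]/G)$. So it has the same character as $V^\vee$, and its only $t\g[t]$-invariant vectors are the constants. Hence the projection onto degree $0$ induces an isomorphism $\cD/\cD'\cong V^\vee$.

By exactness we get a surjection of $\cW$-modules $\bW\to H(V^\vee)$. Let $\lambda\colon\bW\to\CC$ be its composition with $\mathrm{pr}$, so $\lambda\neq0$. The operator $\partial$ descends to $H(V^\vee)$ and raises the weight by $1$. Since there is no weight $-1$, we have $\lambda(\partial\bW)=0$.

The ideal of $\bW$ generated by $w$ is spanned by the elements $\partial^j(a_{(n)}w)$ with $a\in\bW$. By skew-symmetry it lies in $\sum_nw_{(n)}\bW+\partial\bW$. By Lemma~\ref{lem:generate} it equals $\bW$. Hence $\lambda(w_{(n)}\bW)\neq0$ for some $n$.
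\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jantzen}]
Let $M\subset V_\KK$ be a graded $\widehat\g$-stable $A$-submodule containing $\epsilon^jV_A$ for some $j$. The torsion modules $M/\epsilon^jV_A$ and $V_\KK/M$ are unions of finite extensions of objects of $\KL_\kappa$. So their cohomology is concentrated in degree $0$. The same then holds for $M$, and
\[
H(M)\subset\cW_\KK,\qquad H(M)/\epsilon H(M)=H(M/\epsilon M).
\]
For two such submodules, the sequence $0\to M\cap M'\to M\oplus M'\to M+M'\to0$ gives $H(M\cap M')=H(M)\cap H(M')$.

The $A$-module $H(V_A^\vee)[n]$ is torsion-free of rank $\dim\cW[n]$. By Lemma~\ref{lem:euler}, its reduction modulo $\epsilon$ has the same dimension. It is therefore free. In particular $H(V_A^\vee)[0]=\epsilon^{-i_0}A\vac$ for some $i_0\geq0$. Put $\mathcal M=\epsilon^{i_0}H(V_A^\vee)$.

For $a\in\cW_A$ and $v\in\mathcal M$, formula \eqref{eq:invariance} gives
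\begin{equation}\label{eq:pairing}
(e^{zL_{-1}}a,v)=\bigl(\vac,\,Y(e^{zL_1}e^{\pi iL_0}z^{-2L_0}a,z^{-1})v\bigr).
\end{equation}
Since $\mathcal M$ is a $\cW_A$-module with $\mathcal M[0]=A\vac$, we get $(\cW_A,\mathcal M)\subset A$. Modulo $\epsilon$ this is a pairing of $\cW$ with $H(V^\vee)$, for which $(\vac,\cdot)$ is a nonzero multiple of $\mathrm{pr}$.

Its kernel in $\cW$ is graded and stable under $L_{\pm1}$. Suppose that the kernel is nonzero, and take a nonzero element $w$ of least weight in it. Then $L_1w=0$, and \eqref{eq:pairing} gives $\mathrm{pr}(Y(w,z^{-1})v)=0$ for all $v$. This contradicts Proposition~\ref{prop:faithful}. As the ranks agree, the pairing of $\cW_A[n]$ with $\mathcal M[n]$ is perfect. So the form on $\cW_\KK$ is nondegenerate, and $\mathcal M=\cW_A^\vee$.

It follows that $H(V_A^i)=\cW_A\cap\epsilon^{i-i_0}\cW_A^\vee$. The kernel of $V_A^i\to\cF^iV$ is $\epsilon V_A^{i-1}$, which has no higher cohomology. Hence $H(V_A^i)$ maps onto $H(\cF^iV)$, and $H(\cF^iV)=\cF^{i-i_0}\cW$.
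\end{proof}

\begin{cor}\label{cor:quotient}
For all $\g$, $f$ and $\kappa$, one has $\cW_\kappa(\g,f)=H(V/\cF^{i_0+1}V)$. Exactly one irreducible graded subquotient $L$ of $V$ satisfies $H(L)[0]\neq0$. It lies in the $i_0$-th Jantzen layer, and $H(L)\cong\cW_\kappa(\g,f)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:jantzen}, both $V/\cF^{i_0+1}V$ and $\cF^{i_0}V/\cF^{i_0+1}V$ reduce to $\cW/\cF^1\cW$. The functor $M\mapsto H(M)[0]$ is exact, and it kills the subquotients of $V$ that live in large degrees, by the proof of Lemma~\ref{lem:euler}. Since $\dim\cW[0]=1$, a local composition series of $V$ contains exactly one factor $L$ as stated. The module $H(L)$ is a nonzero graded subquotient of $\cW/\cF^1\cW$, so it is all of it.
\end{proof}

\section{Vacuum determinant and minimal conformal weights}

For $\kk\in\QQ_{>0}$, set
\begin{equation}\label{eq:Theta}
\Theta_\kk(\zeta)=\sum_{\alpha\in\Delta^+}\sum_{j\in\ZZ}
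\zeta^{\,jq_\alpha(jp_\alpha+\langle\rho,\alpha^\vee\rangle)}\,\chi_{jp_\alpha\alpha}(\zeta).
\end{equation}
Let $d_1,\dots,d_\ell$ be the exponents of $\g$. By Theorem~\ref{thm:known}(1),
\[
\ch\cW=\prod_{j\geq0}\prod_{m\geq1}(1-\zeta^{j+m})^{-\dim(\g^f\cap\g_{-j})}.
\]

\begin{theorem}\label{thm:det}
The polynomials $\det_n$ are nonzero, the series $\Theta_\kk$ belong to $\ZZ[[\zeta^{1/2}]]$, and the orders of vanishing at a point $\kk\in\CC$ are given by
\[
\sum_n(\operatorname{ord}_\kk\det\nolimits_n)\,\zeta^n=\ch\cW\cdot
\begin{cases}
\Theta_\kk(0)-\Theta_\kk(\zeta),&\kk\in\QQ_{>0},\\[1mm]
\displaystyle\sum_{i=1}^\ell\sum_{m>d_i}\frac{\zeta^m}{1-\zeta^m},&\kk=0,\\[4mm]
0,&\text{otherwise}.
\end{cases}
\]
The integer $i_0$ of Theorem~\ref{thm:jantzen} is the constant term of $\Psi_\kappa(\zeta)$.
\end{theorem}

\begin{proof}
The determinants are nonzero by Theorem~\ref{thm:jantzen}. By the Jantzen sum formula, the left side is $\sum_{i\geq1}\ch\cF^i\cW$. Apply Lemma~\ref{lem:euler} to $\bigoplus_{i\geq1}\cF^iV$. Theorems~\ref{thm:GK} and~\ref{thm:jantzen} give
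\begin{equation}\label{eq:sum}
\sum_{i\geq1}\ch\cF^i\cW=(\Psi_\kappa(\zeta)-i_0)\ch\cW .
\end{equation}
The left side involves only positive powers of $\zeta$. So $\Psi_\kappa(\zeta)$ is a power series with constant term $i_0$. If $\kk\notin\QQ_{\geq0}$, then $V$ is simple and $\Psi_\kappa=0$.

For a term of \eqref{eq:Psi} we have $s_\alpha(\rho-r\alpha)=\rho+m\kk_\alpha\alpha$, and so $\chi_{-r\alpha}=-\chi_{m\kk_\alpha\alpha}$. If $\kk=0$, this equals $-1$, and $r$ is the height of $\alpha^\vee$. The number of coroots of height $r$ is $\#\{i:d_i\geq r\}$. This gives the second case.

Let $\kk\in\QQ_{>0}$. Then $m=jq_\alpha$ with $j\geq1$, and
\[
\Psi_\kappa=-\sum_{\alpha\in\Delta}\ \sum_{j\geq1,\ r\geq1}\zeta^{jq_\alpha r}\chi_{jp_\alpha\alpha},
\qquad r=jp_\alpha+\langle\rho,\alpha^\vee\rangle .
\]
We have
\begin{equation}\label{eq:norm}
\|\rho+jp_\alpha\alpha\|^2-\|\rho\|^2=2\kk\,jq_\alpha r .
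\end{equation}
If $j\geq1$ and $r<0$, the integral weight $\rho+jp_\alpha\alpha$ is shorter than $\rho$. It is then singular, and $\chi_{jp_\alpha\alpha}=0$. The finitely many terms with $r=0$ or $j=0$ are constants. Finally, the summand is unchanged by $(\alpha,j)\mapsto(-\alpha,-j)$. Hence $\Psi_\kappa(\zeta)+\Theta_\kk(\zeta)$ is constant, which gives the first case.
\end{proof}

For the Virasoro algebra, for example, the theorem gives $\det_2=\kk(2\kk-3)(3\kk-2)$.

Let $\kk\in\QQ_{>0}$ with $p\geq2$. Following \cite{JW}, write $qD_p$ for the minimal conformal weight of $N_\kappa(\g)$. Let $\mathcal P_p$ be the set of highest weights of the $\g$-module $N_\kappa(\g)[qD_p]$. Both $D_p$ and $\mathcal P_p$ are independent of $q$, and they are listed in \cite{JW} for types $B$ and $C$.

\begin{prop}\label{prop:minimal}
Let $n_{\min}$ be the minimal conformal weight of the maximal ideal of $\cW^\kappa(\g,f)$.
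\begin{enumerate}
\item If $q>(D_p+1)\theta(x)$, then $n_{\min}=qD_p-\max_{\nu\in\mathcal P_p}\nu(x)$.
\item If $\g$ is simply laced, $p\geq h$ and $q>\theta(x)$, then
\[
n_{\min}=(p-h+1)(q-\theta(x)).
\]
If moreover $f$ is principal, then $\det_{n_{\min}}$ has a simple zero at $\kk$.
\end{enumerate}
\end{prop}

For principal $f$, compare the weight in (2) with \cite[\S2]{CL}.

\begin{proof}
The character $\chi_{-r\alpha}$ is zero or $\pm\chi_\nu$, with $\nu=w\rho-\rho-rw\alpha$ dominant. Since $\nu(x)\leq r\theta(x)$, the term of $\Psi_\kappa(\zeta)$ indexed by $(r,m,\alpha)$ has order at least $r(m-\theta(x))$ in $\zeta$. Also $q$ divides $m$.

(1) Write $rm=qD$, so that $r\leq D$. The terms with $D<D_p$ cancel. Those with $D>D_p$ have order at least $(D_p+1)(q-\theta(x))>qD_p$. Those with $D=D_p$ add up to $\zeta^{qD_p}\sum_{\nu\in\mathcal P_p}a_\nu\chi_\nu(\zeta)$ with all $a_\nu>0$, by Theorem~\ref{thm:GK}. The order of this sum is the stated number, which is positive. Now use \eqref{eq:sum}.

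(2) Here $m\geq q$ and $r\geq p-h+1$. Equality holds in both only for $m=q$ and $\alpha=-\theta$. That term is $\zeta^{rq}\chi_{r\theta}(\zeta)$, and all other terms have larger order. If $x$ is regular, its lowest coefficient is $1$. Now use \eqref{eq:sum}.
\end{proof}

\section{Simplicity of $\cW^\kappa(\g,f)$}

\begin{theorem}\label{thm:simple}
The vertex algebra $\cW^\kappa(\g,f)$ is simple if and only if one of the following holds.
\begin{enumerate}
\item $V^\kappa(\g)$ is simple; that is, $\kk\notin\QQ_{\geq0}$, or $r^\vee\kk=1/q$ with $q\in\ZZ_{\geq1}$.
\item $f$ is principal and $\kk\in\ZZ_{\geq1}$.
\end{enumerate}
\end{theorem}

We treat principal and subregular $f$ in Lemma~\ref{lem:theta}, and then pass to the remaining orbits.

For principal $f$, every simple root takes the value $1$ on $x$. For subregular $f$ we use the weighted Dynkin diagrams \cite{CM}. In type $A_{2n}$, two simple roots take the value $\frac12$ and the others take the value $1$. In all other types, one short simple root $\beta_0$ takes the value $0$ and the others take the value $1$.

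Put $\varpi(\mu)=1$ if $x$ is regular, and $\varpi(\mu)=\langle\mu,\beta_0^\vee\rangle$ otherwise. Let $W_x$ be the stabilizer of $x$. The Weyl character formula gives
\[
\chi_\lambda(\zeta)\prod_{\alpha(x)>0}\bigl(\zeta^{-\alpha(x)/2}-\zeta^{\alpha(x)/2}\bigr)
=\frac1{|W_x|}\sum_{w\in W}\det(w)\,\varpi(w(\lambda+\rho))\,\zeta^{-(w(\lambda+\rho)|x)}.
\]
Insert this in \eqref{eq:Theta}, put $\beta=\pm w\alpha$, and use \eqref{eq:norm}. We find that the series
\begin{equation}\label{eq:Xi}
\Xi=\sum_{\beta\in\Delta^+}\sum_{w\in W}\sum_{j\in\ZZ}
\det(w)\,\varpi(w\rho+jp_\beta\beta)\,\zeta^{\|w\rho+jp_\beta\beta-\kk x\|^2/2\kk}
\end{equation}
is the product of $\Theta_\kk$ with a nonzero finite linear combination of powers of $\zeta$.

\begin{lem}\label{lem:theta}
Let $\kk\in\QQ_{>0}$ and $p\geq2$.
\begin{enumerate}
\item If $f$ is principal and $\kk\in\ZZ$, then $\Theta_\kk=0$.
\item If $f$ is subregular, or if $f$ is principal and $\kk\notin\ZZ$, then $\Theta_\kk$ is not constant.
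\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $p_\beta=\kk_\beta$ and $\beta(x)\in\ZZ$. The involution $(w,j)\mapsto(s_\beta w,\beta(x)-j)$ applies $s_\beta$ to the vector $w\rho+jp_\beta\beta-\kk x$ and changes the sign of the term. So $\Xi=0$.

(2) It suffices to show that $\Xi$ has infinitely many nonzero terms. Fix a root length as follows. If $f$ is principal and $q=1$, take the long roots; then $r^\vee\nmid p$ and $(p_\beta,q_\beta)=(p,r^\vee)$. In all other cases take the short roots. Let $b_0\in\{0,\frac12,1\}$ be the least value of $\beta(x)$ on the positive roots of this length. It is attained at a simple root. By our choice,
\begin{equation}\label{eq:choice}
p_\beta\geq2,\qquad\text{and}\qquad b_0\notin q_\beta\ZZ\ \text{ if $x$ is regular}.
\end{equation}

For any $\beta\in\Delta^+$ and $w\in W$, let $C(\beta,w)$ be the squared length of the component of $w\rho-\kk x$ orthogonal to $\beta$. The exponent in \eqref{eq:Xi} is
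\[
\frac1{2\kk}\Bigl(C(\beta,w)+\frac{\|\beta\|^2}4\,n^2\Bigr),
\qquad n=\langle w\rho-\kk x,\beta^\vee\rangle+2jp_\beta .
\]
With $a=\langle w\rho,\beta^\vee\rangle$ and $b=\beta(x)$, we have
\[
C(\beta,w)=\|\rho\|^2-\frac{a^2\|\beta\|^2}4+\kk^2\Bigl(\|x\|^2-\frac{b^2}{\|\beta\|^2}\Bigr)-\kk\bigl((w\rho|x)+(s_\beta w\rho|x)\bigr).
\]
The numbers $(w\rho|x)$ and $(s_\beta w\rho|x)$ are at least $-(\rho|x)$ and differ by $|a|b$. So the last term is at most $\kk(2(\rho|x)-|a|b)$. Equality holds exactly when $w$ or $s_\beta w$ lies in $W_xw_0$, where $w_0$ is the longest element.

The resulting upper bound for $C(\beta,w)$ is strictly decreasing in $|a|\geq1$ and in $b\geq0$. Hence, among the roots of the chosen length, $C(\beta,w)$ is maximal exactly when $\beta$ is simple, $\beta(x)=b_0$ and $w\in\{w_0,s_\beta w_0\}$. Let $\Xi'$ be the part of $\Xi$ coming from these pairs, and put $\xi=\zeta^{\|\beta\|^2/8\kk}$.

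\smallskip
\noindent\textbf{Case 1.} $x$ is regular. Up to a nonzero monomial, $\Xi'$ equals
\[
\sum_{j\in\ZZ}\Bigl(\xi^{(2jp_\beta+1-\kk_\beta b_0)^2}-\xi^{(2jp_\beta-1-\kk_\beta b_0)^2}\Bigr).
\]
A positive and a negative term can have the same exponent only if $1\in p_\beta\ZZ$ or $\kk_\beta b_0\in p_\beta\ZZ$. Both are excluded by \eqref{eq:choice}.

\smallskip
\noindent\textbf{Case 2.} $x$ is not regular. Then $\beta=\beta_0$ and, up to a nonzero monomial, $\Xi'$ equals
\[
\sum_{j\in\ZZ}(2jp+1)\,\xi^{(2jp+1)^2}.
\]
The exponents are distinct because $p\geq2$.

\smallskip
In both cases $\Xi'$ has a nonzero coefficient for every $n$ in an arithmetic progression. Suppose that a term of $\Xi-\Xi'$, with parameter $n'$, has the same exponent. If its root has the chosen length, then $n^2-n'^2$ is one of finitely many nonzero constants. If its root has the other length, then $n^2-(r^\vee)^{\pm1}n'^2$ is one of finitely many constants, with $r^\vee\in\{2,3\}$.

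The numbers $n,n'$ are rational with bounded denominators. Equations of the first kind have finitely many solutions. Those of the second kind are Pell equations, with $O(\log X)$ solutions satisfying $|n|\leq X$. So infinitely many terms of $\Xi'$ survive in $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
In case (1), $\Psi_\kappa=0$. In case (2), either (1) holds or $\Theta_\kk=0$ by Lemma~\ref{lem:theta}(1). By \eqref{eq:sum} and Theorem~\ref{thm:det}, the form is then nondegenerate. As $\kk\neq0$, the algebra $\cW$ is simple.

If $\kk=0$, the form is degenerate by Theorem~\ref{thm:det}, so $\cW$ is not simple. Now let $\kk\in\QQ_{>0}$ and $p\geq2$. By Lemma~\ref{lem:theta}(2), $\cW$ is not simple if $f$ is subregular, or if $f$ is principal and $\kk\notin\ZZ$.

Finally, let $f$ be any nonprincipal nilpotent element, and let $f'$ be subregular. Theorem~\ref{thm:jantzen} for $f'$ gives an ideal $I\subset V$ such that $H_{f'}(I)$ is the maximal ideal of $\cW^\kappa(\g,f')$. So $H_{f'}(V/I)\neq0$, and $H_{f'}(I')\neq0$ for some finitely generated submodule $I'\subset I$. By Theorem~\ref{thm:known}(3), both $X_{V/I}$ and $X_{I'}$ contain the closure of the subregular orbit, and hence contain $f$. Therefore $H_f(V/I)\neq0$ and $H_f(I)\neq0$. Thus $H_f(I)$ is a nonzero proper ideal of $\cW^\kappa(\g,f)$.
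\end{proof}

The following statement was proved for $f=0$ by Arakawa, Jiang and Moreau \cite{AJM}.

\begin{cor}
The algebra $\cW^\kappa(\g,f)$ is simple if and only if $X_{\cW_\kappa(\g,f)}=\mathcal S_f$.
\end{cor}

\begin{proof}
If $\cW$ is simple, use Theorem~\ref{thm:known}(3). Otherwise $\cW_\kappa(\g,f)=H(V/I)$ with $I=\cF^{i_0+1}V\neq0$. If $\kk\neq0$, then $I$ contains a nonzero singular vector, whose image in $\CC[\g]$ is nonzero by \cite{AJM}. If $\kk=0$, then $i_0=0$ and $V/I=L_\kappa(\g)$, to which the main theorem of \cite{AJM} applies. In both cases $X_{V/I}\neq\g$. Since $G\cdot\mathcal S_f$ is dense in $\g$, the variety $X_{V/I}$ does not contain $\mathcal S_f$.
\end{proof}

\section{Unitarity in types $A$, $D$ and $E$}

In this section $\g$ is simply laced, $f$ is principal and $\kk\neq0$. Write $\kk=b^2$ and $Q=b-b^{-1}$. The central charge is
\[
c=\ell\bigl(1-h(h+1)Q^2\bigr).
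\]
By a \emph{conjugation} we mean an antilinear involutive automorphism $\phi$ that fixes the conformal vector. It defines a Hermitian form $\langle u,v\rangle_\phi=(\phi u,v)$. A vertex operator algebra is \emph{unitary} if this form is positive definite for some conjugation \cite{DL}.

\begin{theorem}\label{thm:unitary}
The simple algebra $\cW_\kappa(\g,f)$ is unitary if and only if $c\in[\ell,\infty)$ or
\[
c=\ell\Bigl(1-\frac{h(h+1)}{m(m+1)}\Bigr)\quad\text{for some integer }m\geq h.
\]
\end{theorem}

We first recall the Miura realization \cite[Chapter~15]{FB}, \cite{Ar17}, and then determine the possible conjugations in Lemma~\ref{lem:conjugation}.

Let $\pi$ be the Heisenberg vertex algebra of $(\h,(\cdot|\cdot))$, with standard conformal vector $\omega_0$. For every $b\in\CC^\times$, the Miura map identifies $\cW$ with a graded subalgebra $\cW_b\subset\pi$ whose conformal vector is $\omega_0+Q\partial\rho$. It has free generators depending polynomially on $b^{\pm1}$. The induced map on Zhu's $C_2$-algebras identifies $R_\cW$ with $S(\h)^W\subset S(\h)=R_\pi$. For generic $b$,
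\begin{equation}\label{eq:screening}
\cW_b=\bigcap_{\alpha\text{ simple}}\mathrm{Vir}_\alpha(Q)\otimes\pi_{\alpha^\perp},
\end{equation}
where $\mathrm{Vir}_\alpha(Q)$ is generated by $\frac14\alpha_{(-1)}\alpha+\frac Q2\partial\alpha$.

Let $\Gamma$ be the group of diagram automorphisms, acting on $\pi$. Let $\iota$ be the automorphism of $\pi$ induced by $-1$ on $\h$. Let $\tau$ be the antilinear automorphism that fixes the roots. By \eqref{eq:screening} and continuity, for all $b$ the space $\cW_b$ is $\Gamma$-stable and
\begin{equation}\label{eq:symmetries}
\cW_{-1/b}=\cW_b,\qquad \iota\cW_b=\cW_{-b},\qquad \tau\cW_b=\cW_{\bar b}.
\end{equation}
The inclusion $\subset$ in \eqref{eq:screening} also persists for all $b$. At $b=1$ it shows that $W$ fixes $\cW_1$ pointwise. So $\iota$ acts on $\cW_1$ as the central element $\sigma_0=-w_0$ of $\Gamma$. The algebra $(\pi,\omega_0)$ is unitary for $\tau\iota$. Consequently,
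\begin{equation}\label{eq:base}
\langle\cdot,\cdot\rangle_{\tau\iota}=\langle\cdot,\cdot\rangle_{\tau\sigma_0}\ \text{ is positive definite on }\cW_1 .
\end{equation}

\begin{lem}\label{lem:conjugation}
Let $b$ be real, and let $\phi$ be a conjugation of $\cW_b$ whose form is positive definite in weights $\leq h$. Then $\phi=\tau\sigma$ for some $\sigma\in\Gamma$ with $\sigma^2=1$.
\end{lem}

\begin{proof}
Let $g$ be an automorphism of $\cW_b$ fixing the conformal vector. For $u,v\in\pi$, Wick's formula shows that the image of $u_{(1)}v$ in $S(\h)$ is $(\nabla\bar u|\nabla\bar v)$, where the bar denotes the image in $S(\h)$. So $g$ induces a graded automorphism of $S(\h)^W$ that preserves this pairing.

The pairing is nondegenerate exactly on the regular part of $\h/W$. Near a regular point, the induced automorphism of $\h/W$ therefore lifts to a holomorphic local isometry of $\h$. This lift is affine, and it is linear because the grading is preserved. It normalizes $W$, so it permutes the roots and lies in $W\rtimes\Gamma$. Thus $g=\sigma u$, where $\sigma\in\Gamma$ and $u$ acts trivially on $R_\cW$.

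Automorphisms that are trivial on $R_\cW$ act trivially on the associated graded space of the Li filtration. So they are unipotent on each weight space. The adjoint of $u$ for $\langle\cdot,\cdot\rangle_\phi$ is $u^*=\phi u^{-1}\phi$, which is also trivial on $R_\cW$. In weights $\leq h$, the operator $u^*u$ is positive and unipotent, so it is the identity. There $u$ is unitary and unipotent, so it is the identity too. These weights contain the generators, and hence $u=1$. Apply this to $g=\tau\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
The conformal vector has squared norm $c/2$, so unitarity requires $c\in\RR_{\geq0}$. We may therefore assume that $Q^2$ is real and $Q^2\leq1/h(h+1)$.

\smallskip
\noindent\textbf{Case 1.} $c\geq\ell$.
Then $b$ lies in the connected set $\{|b|=1\}\cup i\RR^\times$. By \eqref{eq:symmetries}, $\tau\iota$ is a conjugation of $\cW_b$ for every $b$ in this set. On this set $b^2$ is a positive rational number only when $b^2=1$. So the Hermitian form is nondegenerate throughout, by Theorem~\ref{thm:simple}. It is positive definite at $b=1$ by \eqref{eq:base}, and hence everywhere on the set.

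\smallskip
In the remaining cases, \eqref{eq:symmetries} allows us to assume that $b>1$. Then $1<\kk\leq(h+1)/h$.

\smallskip
\noindent\textbf{Case 2.} $\kk=(m+1)/m$ with $m\geq h$.
These are the discrete values of $c$ in the statement. By \cite{ACL}, $\cW_\kappa(\g,f)$ is the commutant of $L_{m-h+1}(\g)$ in $L_{m-h}(\g)\otimes L_1(\g)$, and it is unitary.

\smallskip
\noindent\textbf{Case 3.} $\frac{m+1}m<\kk<\frac m{m-1}$ with $m\geq h+1$.
Put
\[
\kk_0=\frac{m+1}m,\qquad n_0=(m-h+2)(m-h+1).
\]
The integer $n_0$ is even and at least $6$.

A reduced fraction $p'/q'$ in $(1,\kk]$ satisfies $p'>q'\geq m$. Since $\theta(x)=h-1$, Proposition~\ref{prop:minimal}(2) shows that at this level the form first degenerates in weight $(p'-h+1)(q'-h+1)$. This exceeds $n_0$ unless $p'/q'=\kk_0$. There is no degeneration at $1$ or at irrational points. So on the interval $[1,\kk]$,
\begin{equation}\label{eq:zeros}
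\begin{gathered}
\det\nolimits_n\text{ has no zero for }n<n_0,\\
\det\nolimits_{n_0}\text{ has exactly one zero, which is simple and lies at }\kk_0 .
\end{gathered}
\end{equation}
If $\kk$ itself is rational, its denominator is at least $2m-1$. The form at $\kk$ is then nondegenerate in all weights $\leq(h+2)^2$. In every case, $\cW_b$ and its simple quotient agree in weights $\leq\max(n_0,2h)$.

Suppose that $\cW_\kappa(\g,f)$ is unitary for a conjugation $\phi$. The algebra $\cW_b$ is freely generated in weights $\leq h$, and the operator products of its generators lie in weights $<2h$. So $\phi$ lifts to a conjugation of $\cW_b$. By Lemma~\ref{lem:conjugation}, $\phi=\tau\sigma$.

Now $\tau\sigma$ is a conjugation of $\cW_{b'}$ for every $b'\in[1,b]$. Its Hermitian forms vary analytically with $b'$, and their determinants differ from $\det_n$ by nonvanishing factors. By \eqref{eq:zeros}, the form at $b'=1$ is positive definite in weights $<n_0$ and has negative determinant in weight $n_0$. Put $\sigma_1=\sigma_0\sigma$. Comparing with \eqref{eq:base}, we see that the involution $\sigma_1$ is trivial in weights $<n_0$ and nontrivial in weight $n_0$.

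A nontrivial diagram involution first acts nontrivially in weight $3$ in type $A$, in weight $5$ in type $E_6$, and in weight $\ell$ in type $D_\ell$. Since $n_0\geq6$, we must have $\g=D_\ell$ with $\ell=n_0$.

In this case the $(-1)$-eigenspace of $\sigma_1$ in weight $\ell$ is spanned by a generator $\mathrm{Pf}$ whose image in $S(\h)^W$ is the Pfaffian. Its squared norm is negative at $b'=1$ and positive at $b'=b$, so it vanishes in between. The generator is orthogonal to the $(+1)$-eigenspace. By \eqref{eq:zeros}, it therefore lies in the maximal ideal at $\kk_0$.

Highest weights of $\cW$ are parametrized by $\lambda\in\h/W$ \cite{Ar07}. The zero mode of $\mathrm{Pf}$ acts on a highest weight vector by a polynomial in $\lambda$ of degree $\ell$ which is $W$-invariant and odd under $\sigma_1$. This is a nonzero multiple of $\lambda_1\cdots\lambda_\ell$. By \cite{Ar15b}, the simple quotient at $\kk_0$ has a module with parameter
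\[
\lambda=\mu+\rho-\kk_0\rho
\]
for each dominant integral $\mu$ with $(\mu|\theta)\leq m+1-h$. Take $\mu=(\frac12,\dots,\frac12)$. The coordinates of $\lambda$ are $\frac12-\frac jm$ for $0\leq j\leq\ell-1$. None of them is zero, because $m\geq h+1=2\ell-1$. So $\mathrm{Pf}$ is nonzero in the simple quotient at $\kk_0$, a contradiction.
\end{proof}

Given a conjugation $\phi$ of $\cW$, call a positive energy module \emph{unitary} if it has a positive definite Hermitian form for which the adjoint of $a_{-n}$ is $(-1)^d(\phi a)_n$, for each quasi-primary $a$ of weight $d$. Here $a_n=a_{(n+d-1)}$.

\begin{cor}\label{cor:modules}
If $\cW^\kappa(\g,f)$ has a nonzero unitary positive energy module for some conjugation, then $c$ is one of the values in Theorem~\ref{thm:unitary}.
\end{cor}

\begin{proof}
Let $v$ be a unit vector of lowest energy, and let $a$ be quasi-primary of weight $d\geq1$. For $n\geq1$, the commutator formula gives
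\[
\|a_{-n}v\|^2=(-1)^d\sum_{j=0}^{2d-1}\binom{n+d-1}{j}\bigl\langle v,((\phi a)_{(j)}a)_0\,v\bigr\rangle .
\]
This is a polynomial in $n$ of degree at most $2d-1$. Its coefficient of $n^{2d-1}$ is $\langle a,a\rangle_\phi/(2d-1)!$. Hence $\langle a,a\rangle_\phi\geq0$.

Since $\cW[1]=0$, the algebra $\cW$ is the orthogonal sum of the spaces of quasi-primary vectors and their derivatives, and $\partial^j$ multiplies the form on each such space by a nonnegative number. So the form on $\cW$ is positive semidefinite. Its radical is the maximal ideal, and therefore $\cW_\kappa(\g,f)$ is unitary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar05} T.~Arakawa, \emph{Representation theory of superconformal algebras and the Kac--Roan--Wakimoto conjecture}, Duke Math. J. \textbf{130} (2005), 435--478.

\bibitem{Ar07} T.~Arakawa, \emph{Representation theory of $W$-algebras}, Invent. Math. \textbf{169} (2007), 219--320.

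\bibitem{Ar15a} T.~Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem{Ar15b} T.~Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. \textbf{182} (2015), 565--604.

\bibitem{Ar17} T.~Arakawa, \emph{Introduction to $W$-algebras and their representation theory}, in: Perspectives in Lie Theory, Springer, 2017; arXiv:1605.00138.

\bibitem{Ar18} T.~Arakawa, \emph{Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties}, arXiv:1811.01577.

\bibitem{ACL} T.~Arakawa, T.~Creutzig and A.~Linshaw, \emph{$W$-algebras as coset vertex algebras}, Invent. Math. \textbf{218} (2019), 145--195.

\bibitem{AvE} T.~Arakawa and J.~van Ekeren, \emph{Rationality and fusion rules of exceptional $W$-algebras}, J. Eur. Math. Soc. \textbf{25} (2023), 2763--2813.

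\bibitem{AJM} T.~Arakawa, C.~Jiang and A.~Moreau, \emph{Simplicity of vacuum modules and associated varieties}, J. \'Ec. polytech. Math. \textbf{8} (2021), 169--191.

\bibitem{AG} S.~Arkhipov and D.~Gaitsgory, \emph{Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002), 165--210.

\bibitem{BS} P.~Bouwknegt and K.~Schoutens, \emph{$W$ symmetry in conformal field theory}, Phys. Rep. \textbf{223} (1993), 183--276.

\bibitem{CTW} S.~Carpi, Y.~Tanimoto and M.~Weiner, \emph{Unitary representations of the $W_3$-algebra with $c\geq2$}, Transform. Groups \textbf{28} (2023), 561--590.

\bibitem{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.

\bibitem{CL} T.~Creutzig and A.~Linshaw, \emph{Trialities of $W$-algebras}, Camb. J. Math. \textbf{10} (2022), 69--194.

\bibitem{DR} G.~Dhillon and S.~Raskin, \emph{Localization for affine $W$-algebras}, Adv. Math. \textbf{413} (2023).

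\bibitem{DL} C.~Dong and X.~Lin, \emph{Unitary vertex operator algebras}, J. Algebra \textbf{397} (2014), 252--277.

\bibitem{FB} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem{FQS} D.~Friedan, Z.~Qiu and S.~Shenker, \emph{Conformal invariance, unitarity, and critical exponents in two dimensions}, Phys. Rev. Lett. \textbf{52} (1984), 1575--1578.

\bibitem{GKO} P.~Goddard, A.~Kent and D.~Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. \textbf{103} (1986), 105--119.

\bibitem{GMS} V.~Gorbounov, F.~Malikov and V.~Schechtman, \emph{On chiral differential operators over homogeneous spaces}, Int. J. Math. Math. Sci. \textbf{26} (2001), 83--106.

\bibitem{GK} M.~Gorelik and V.~Kac, \emph{On simplicity of vacuum modules}, Adv. Math. \textbf{211} (2007), 621--677.

\bibitem{JSW} C.~Jiang, J.~Song and T.~Wu, \emph{Maximal ideals of universal affine vertex algebras}, arXiv:2612.10317.

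\bibitem{JW} C.~Jiang and T.~Wu, \emph{On minimal singular vectors of $V^\kappa(\g)$ for types $B$ and $C$}, arXiv preprint, November 2026.

\bibitem{KMP} V.~Kac, P.~M\"oseneder Frajria and P.~Papi, \emph{Invariant Hermitian forms on vertex algebras}, Commun. Contemp. Math. \textbf{24} (2022).

\bibitem{KRW} V.~Kac, S.-S.~Roan and M.~Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003), 307--342.

\bibitem{KW04} V.~Kac and M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004), 400--458; corrigendum, Adv. Math. \textbf{193} (2005), 453--455.

\bibitem{KW08} V.~Kac and M.~Wakimoto, \emph{On rationality of $W$-algebras}, Transform. Groups \textbf{13} (2008), 671--713.

\bibitem{Li} H.~Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra \textbf{96} (1994), 279--297.

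\bibitem{Miz} S.~Mizoguchi, \emph{Determinant formula and unitarity for the $W_3$ algebra}, Phys. Lett. B \textbf{222} (1989), 226--230.

\end{thebibliography}

\end{document}
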